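\documentclass{article}
\usepackage{amsmath,amssymb}
\title{The singular locus of a Feynman integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{\noindent{\it Proof}\/. }
\newcommand{\QED}{ Q.E.D.\bigbreak}

\begin{document}
\maketitle

\noindent
{\bf Abstract.}
We determine the singular locus of the dimensionally regularized Feynman integral of an arbitrary graph with independent masses and invariants, away from the external Gram determinant. It contains every solution of the Landau equations. We also prove that every variety over $\overline{\Q}$ is stably birational to a component of the singular locus of a Feynman integral, already in dimension four.

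\section{Introduction}

For a finitely generated module $N$ over the Weyl algebra $D$ of a complex vector space, we write $\Ch(N)$ for the characteristic variety. The singular locus $\Sing(N)$ consists of the points over which $\Ch(N)$ contains a non-zero covector. For a germ $f$ of a holomorphic function, put $\Sing(f)=\Sing(Df)$, where $Df\simeq D/\Ann f$. Our general reference on $D$-modules is \cite{HTT}.

Let $G$ be a connected graph with edge set $E$, $\ell$ loops and $k\geq 0$ independent external momenta. The momentum through an edge $e$ is a linear combination of the loop momenta and the external momenta, with coefficient vector $v_e\in\R^{\ell+k}$. The first $\ell$ coordinates of $v_e$ are called its loop part. Put $V=\C^E\times\Sym_k$, where $\Sym_k$ is the space of symmetric $k\times k$ matrices. We write $\xi=(x,w)\in V$ and $\zeta=(z,s)\in V^*$, with $\langle\zeta,\xi\rangle=z\cdot x+\tr(sw)$. Define
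\[
M(\xi)=\sum_{e\in E}x_ev_ev_e^T-\begin{pmatrix}0&0\\0&w\end{pmatrix}
=\begin{pmatrix}M_0&M_1\\M_1^T&M_2-w\end{pmatrix},
\]
\[
U=\det M_0,\qquad R=M_2-M_1^TM_0^{-1}M_1,\qquad
\Delta=(-1)^k\det M=U\det(w-R).
\]
Up to a constant, the Feynman integral of $G$ in dimension $d$ with exponents $\nu=(\nu_e)$ is
\begin{equation}\label{eq:I}
I_G(z,s)=\int_{\R_{>0}^E}x^{\nu-1}\,U(x)^{-d/2}\,e^{-z\cdot x-\tr(sR(x))}\,dx .
\end{equation}
Here $z_e$ is the squared mass of $e$ and $s$ is the Gram matrix of the external momenta. All entries of $z$ and $s$ are independent variables. By dimensional regularization we mean the analytic continuation of (\ref{eq:I}) in $d$, under the condition
\begin{equation}\label{eq:star}
d\in\C\setminus\Q,\qquad \nu_e\in\Z_{>0}\quad(e\in E).
\end{equation}

If $G$ consists of two vertices joined by edges $0,\ldots,m$ and $k=0$, then $I_G$ is a power of $z_0$ times a solution of Lauricella's system for $F_C$ in the ratios $z_i/z_0$ (cf.\ \cite{BBBS,BFGMT}). Hattori and Takayama \cite{HT} determined the singular locus of that system; it consists of the coordinate hyperplanes and the hypersurface $\prod(\sqrt{z_0}\pm\cdots\pm\sqrt{z_m})=0$. The upper bound had been known, and their contribution was to show that it is attained. We consider the same problem for all graphs.

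We call $S\subset E$ a {\it sector} if the loop parts of $v_e$, $e\in S$, span $\R^\ell$, that is, if $E\setminus S$ is a forest. Let $\Delta_S$ be the restriction of $\Delta$ to $V_S=\C^S\times\Sym_k$. It is non-zero exactly when $S$ is a sector, and then it is the polynomial $\Delta$ of the reduced graph in which $E\setminus S$ is contracted. Put
\[
Z_S=\{\zeta\in V_S^*\mid \zeta=\lim_j\, (d\log\Delta_S)(\xi_j)\ \mbox{for a sequence with } |\xi_j|\to\infty\}.
\]
Under (\ref{eq:star}), Theorem \ref{th:main} states that on $\{\det s\neq0\}$ the singular locus of $I_G$ is
\begin{equation}\label{eq:locus}
\bigcup_{S\ {\rm sector}} Z_S\times\C^{E\setminus S},
\end{equation}
and that some branch of the function $I_G$ is singular at each point of this set. Theorem \ref{th:euler} identifies it with the Euler discriminant. Theorem \ref{th:landau} shows that every complex solution of the Landau equations, however degenerate, gives a point of it.

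The last section shows that the simple shape of the answer for $F_C$ does not persist. By Theorem \ref{th:murphy}, for every irreducible variety $X$ over $\overline\Q$ there is a graph $G$ such that a component of $\Sing(I_G)$ is birational to the product of $X$ and an affine space. This holds under (\ref{eq:star}), and also for convergent integrals in dimension $d=4$. In contrast, $A$-discriminants are rational \cite{KapH}, and the Landau discriminants of \cite{MiT} are unirational.

Landau \cite{Landau} introduced his equations as necessary conditions for a pinch. Kashiwara and Kawai \cite{KK} proved that Feynman integrals are holonomic and bounded their characteristic varieties from above; see also \cite{SMJO}. Converse results were known for simple pinches \cite{Pham} and for the existence of pinches in the physical region \cite{Collins}. The Euler discriminant was proposed as a description of the singularities in \cite{FMT} and studied in \cite{TW}. The closest earlier theorem is that of Matsubara-Heo \cite{MH}: it is the locus where the integral with {\it generic} exponents becomes singular for {\it some} contour. We treat the single function (\ref{eq:I}), with integer exponents. A sector-by-sector search for escaping critical points, using a different polynomial and subject to several possible failures, is carried out in \cite{CCG}. These works also allow relations among masses and invariants, which we do not. Nor do we decide on which sheet a singularity lies.

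For the graph of $F_C$, the description by Fourier transform and projective duality is in \cite{MHT}. Our auxiliary variable $w$ is a Fourier dual form of Baikov's representation \cite{Baikov}. The last section uses von Staudt's constructions, as do the universality theorems of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil} and the theorem of Belkale and Brosnan \cite{BB} on point counts of graph hypersurfaces. We know of no earlier universality theorem for the singular locus.

\section{An upper bound for the singular locus}

We use the following known results.
\begin{itemize}
\item[(A)] Let $f$ be a non-zero polynomial on a vector space $V$ and $\lambda\in\C$. The characteristic variety of $\C[V][1/f]f^\lambda$ is the set $W(f)$ of limits of sequences $(\xi_j,\,t_j(d\log f)(\xi_j))$ with $t_j\to0$ \cite[Theorem 3.2]{Ginsburg}. If $\lambda\notin\Q$, this module is simple, because the roots of the $b$-function of $f$ are rational \cite{Kashiwara}.
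\item[(B)] If $N$ is regular holonomic and the Euler operator acts locally finitely on $N$, then the Fourier transform of $N$ is regular holonomic \cite[\S7]{Brylinski}.
\end{itemize}
Since $d\log\Delta_S$ is homogeneous of degree $-1$, rescaling the sequences gives
\begin{equation}\label{eq:ZW}
Z_S=\{\zeta\mid(\xi,\zeta)\in W(\Delta_S)\mbox{ for some }\xi\neq0\}.
\end{equation}
In particular, $Z_S$ is Zariski closed.

Put $\lambda=-d/2$, $\varphi=x^{\nu-1}\Delta^\lambda$, $H=\Delta\prod_ex_e$ and ${\cal M}=\C[V][1/H]\varphi$. The real domain
\[
\Omega=\{(x,w)\mid x_e>0\ (e\in E),\ w-R(x)\mbox{ is positive definite}\}
\]
is a union of connected components of the real set $\{H\neq0\}$. By Bernstein's functional equation \cite{Bernstein}, the function $1_\Omega\varphi H^t$, ${\rm Re}\,t\gg0$, extends to a meromorphic family of tempered distributions. Let $u$ be the constant term of its Laurent expansion at $t=0$. It agrees with $\varphi$ on $\Omega$ and is supported in the cone $\{x\geq0,\ w\geq0\}$. Put
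\[
J(\zeta)=\int u(\xi)\,e^{-\langle\zeta,\xi\rangle}d\xi\qquad({\rm Re}\,z>0,\ {\rm Re}\,s>0).
\]
If $k=0$, we take $J$ as the definition of $I_G$ for arbitrary $d$ and $\nu$. It equals (\ref{eq:I}) whenever that integral converges absolutely.

Suppose that (\ref{eq:star}) holds. By resolution of singularities \cite{Atiyah}, $1_\Omega\varphi$ is meromorphic in $(\lambda,\nu)$. Its poles lie where one of finitely many expressions $a\lambda+\sum b_e(\nu_e-1)+c$, with $a,b_e,c\in\Z_{\geq0}$, is a negative integer. This does not happen under (\ref{eq:star}). Hence $u$ is homogeneous and is obtained by continuation in $\lambda$ alone. Integration over $w$ gives
\begin{equation}\label{eq:JI}
J=\Gamma_k\big(\lambda+\tfrac{k+1}{2}\big)\,(\det s)^{-\lambda-(k+1)/2}\,I_G,
\end{equation}
where the multivariate gamma factor is finite and non-zero. So $\Sing(J)$ and $\Sing(I_G)$ agree on $\{\det s\neq0\}$.

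\begin{proposition}\label{prop:factors}
For all $d$ and $\nu$, the module $Du$ has finite length and its composition factors occur in ${\cal M}$. The module $DJ$ is regular holonomic.
\end{proposition}

\pf
Let ${\cal O}$ be the local ring of $\C[t]$ at $0$. Put $\Lambda=(D\otimes{\cal O})\varphi H^t$ and $\Lambda'=(\C[V][1/H]\otimes{\cal O})\varphi H^t$. The functional equation gives $t^a\Lambda'\subset\Lambda\subset\Lambda'$ for some $a$. Any differential relation satisfied by $\varphi H^t$ is satisfied by $1_\Omega\varphi H^t$ for ${\rm Re}\,t\gg0$, and hence for all $t$. Therefore taking constant terms defines a $D$-linear map from $\Lambda$ to distributions. Its image contains $u$, and it kills $t^b\Lambda$ for some $b$. Thus $Du$ is a subquotient of $\Lambda'/t^{a+b}\Lambda'$, which is an iterated extension of copies of ${\cal M}$.

The Laplace transform is injective, so $DJ$ is the Fourier transform of $Du$. Since ${\cal M}$ satisfies the hypotheses of (B), so does $Du$.\QED

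\begin{proposition}\label{prop:fourier}
If $(\xi,\zeta)\in\Ch(D\varphi)$, then $(\zeta,-\xi)\in\Ch(DJ)$. If $u$ is homogeneous, the map $(\xi,\zeta)\mapsto(\zeta,-\xi)$ takes $\Ch(Du)$ onto $\Ch(DJ)$.
\end{proposition}

\pf
An operator $P=\sum c_{\alpha\beta}\zeta^\alpha\partial_\zeta^\beta$ kills $J$ if and only if $\hat P=\sum c_{\alpha\beta}\partial_\xi^\alpha(-\xi)^\beta$ kills $u$. In that case $\hat P$ kills $\varphi$. Let $P_j$ be the sum of the terms with $|\alpha|-|\beta|=j$. As $\varphi$ is homogeneous, each $\hat P_j$ kills $\varphi$. In $P_j$ the terms with maximal $|\beta|$ are those with maximal $|\alpha|$, so the principal symbols of $P_j$ and $\hat P_j$ correspond under our map. The principal symbol of $P$ is a sum of principal symbols of some of the $P_j$. This proves the first assertion. If $u$ is homogeneous, so is $J$, and the same argument applies to $u$ and $J$ in both directions.\QED

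The singular locus of a system can be larger than that of its solutions; an example for $F_C$ is given in \cite{HT}. This does not occur for $DJ$.

\begin{proposition}\label{prop:true}
Let $B$ be a ball which meets $\Sing(J)$. Then some branch of $J$ at a point of $B\setminus\Sing(J)$ does not extend holomorphically to $B$. Every component of $\Sing(J)$ is a hypersurface.
\end{proposition}

\pf
Outside $\Sing(J)$, the module $N=DJ$ is a regular connection. The branches of $J$ span a local subsystem of its solutions. By the Riemann--Hilbert correspondence, this subsystem consists of the solutions vanishing on some algebraic subconnection. The solution $J$ is injective on $N$, so the subconnection is zero. Thus the branches span all solutions.

Suppose that all branches extend to $B$. A basis of them defines a map $N^{an}|_B\to{\cal O}_B^{\,r}$ which is injective outside $\Sing(J)$. A non-zero polynomial vanishing on $\Sing(J)$ acts injectively on $N$, and by flatness on $N^{an}$. So the map is injective on $B$. Then $\Ch(N)$ lies in the zero section over $B$, a contradiction.

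The complement in $B$ of an analytic set of codimension at least two is simply connected, and holomorphic functions extend across such a set. This gives the last assertion.\QED

For a sector $S$, let ${\cal M}_S$ be the direct image of $\C[V_S][1/\Delta_S]\Delta_S^\lambda$ under the inclusion $V_S\subset V$.

\begin{theorem}\label{th:upper}
Assume {\rm(\ref{eq:star})}. The composition factors of ${\cal M}$ are the modules ${\cal M}_S$, and $\Sing(J)$ is contained in {\rm(\ref{eq:locus})}.
\end{theorem}

\pf
As $\nu$ is integral, ${\cal M}=\C[V][1/\prod x_e]\otimes_{\C[V]}\C[V][1/\Delta]\Delta^\lambda$. The composition factors of the first tensor factor are the delta modules along $V_S$, $S\subset E$. The second factor is flat over $\C[V]$. Its tensor product with the delta module along $V_S$ is zero if $\Delta_S=0$, and is ${\cal M}_S$ otherwise. By (A), ${\cal M}_S$ is simple and
\begin{equation}\label{eq:ChMS}
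\Ch({\cal M}_S)=\{(\xi,\zeta)\mid\xi\in V_S,\ (\xi,\zeta|_{V_S})\in W(\Delta_S)\}.
\end{equation}
Now apply Propositions \ref{prop:factors} and \ref{prop:fourier} and (\ref{eq:ZW}).\QED

\section{The singular locus and the reduced graphs}

For the opposite inclusion we show that each ${\cal M}_S$ occurs in $Du$. Write $u_S(\lambda,\nu)$ for the distribution on the real points of $V_S$ defined like $u$ from the vectors $v_e$, $e\in S$.

\begin{proposition}\label{prop:contract}
Assume {\rm(\ref{eq:star})}. For every sector $S$, the module ${\cal M}_S$ is a subquotient of $Du$.
\end{proposition}

\pf
Let $f\in E\setminus S$. Then $E'=E\setminus\{f\}$ is a sector. We claim that
\[
\Big(\Delta\frac{\partial}{\partial x_f}-\lambda\frac{\partial\Delta}{\partial x_f}\Big)u_E(\lambda,\nu)=
\begin{cases}
(\nu_f-1)\,u_E(\lambda+1,\nu-{\bf e}_f)&(\nu_f\geq2),\\
\delta(x_f)\otimes u_{E'}(\lambda+1,\nu|_{E'})&(\nu_f=1).
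\end{cases}
\]
It is enough to check this for ${\rm Re}\,\lambda\gg0$, by integration by parts. The part of $\partial\Omega$ in $\{\Delta=0\}$ contributes nothing, and $\partial/\partial x_f$ is tangent to $\{x_e=0\}$ for $e\neq f$. At a point with $x_f=0$ and all other $x_e>0$, we have $U>0$ and $R$ is continuous. So the remaining part of $\partial\Omega$ is the domain $\Omega$ of $E'$. This gives the claim.

Repeating this step, we obtain $\prod_{f\notin S}\delta(x_f)\otimes u_S(\lambda',\nu|_S)\in Du$ with $\lambda'\in\lambda+\Z$. The module generated by this element is the direct image of the module generated by $u_S(\lambda',\nu|_S)$. Restriction to the domain $\Omega$ of $S$ maps the latter onto a non-zero submodule of $\C[V_S][1/\Delta_S]\Delta_S^\lambda$, which is simple.\QED

\begin{theorem}\label{th:main}
Assume {\rm(\ref{eq:star})}. On $\{\det s\neq0\}$, the singular locus of $I_G$ is the set {\rm(\ref{eq:locus})}. In particular, it does not depend on $d$ and $\nu$. It has pure codimension one, and it is exactly the set of points at which some branch of $I_G$ fails to be holomorphic.
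\end{theorem}

\pf
By Propositions \ref{prop:factors} and \ref{prop:contract} and Theorem \ref{th:upper}, $\Ch(Du)$ is the union of the sets (\ref{eq:ChMS}). By Proposition \ref{prop:fourier} and (\ref{eq:ZW}), $\Sing(J)$ is (\ref{eq:locus}). We conclude by (\ref{eq:JI}) and Proposition \ref{prop:true}.\QED

\begin{example}\rm
For the one-loop graph with two edges and $k=1$, we have $\Delta=w(x_1+x_2)-x_1x_2$. The set $Z_E$ is the dual quadric $-s=(\sqrt{z_1}\pm\sqrt{z_2})^2$. For $S=\{e\}$ we have $\Delta_S=wx_e$ and $Z_S=\{sz_e=0\}$.
\end{example}

Put $g=z\cdot x+\tr(sR)$. Then $F=Ug$ is the second Symanzik polynomial. Put $T=(\C^*)^E$ and let $\chi(\zeta)$ be the Euler characteristic of $T\setminus\{U+F=0\}$. The Euler discriminant is the closure of the set where $\chi(\zeta)$ differs from its generic value.

\begin{theorem}\label{th:euler}
Assume {\rm(\ref{eq:star})}. On $\{\det s\neq0\}$, the singular locus of $I_G$ is the Euler discriminant.
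\end{theorem}

\pf
The Fourier transform $\hat{\cal M}$ of ${\cal M}$ is regular holonomic. It has the same composition factors as $DJ$ up to multiplicities, and so the same singular locus. The Euler characteristic of its derived fiber at $\zeta$ is constant outside the singular locus. By Kashiwara's index theorem, it takes a different value at a general point of each component, because these components are hypersurfaces. It therefore suffices to show that this Euler characteristic is $\pm\chi(\zeta)$, with a fixed sign, when $\det s\neq0$.

The derived fiber is the de Rham complex of $V^\circ=\{H\neq0\}$ twisted by $\varphi e^{-\langle\zeta,\xi\rangle}$. Put $V^\circ_c=V^\circ\cap\{\langle\zeta,\xi\rangle=c\}$. Taking the direct image by $\zeta$ and applying the index formula on the affine line \cite{Deligne}, we find that its Euler characteristic is $\pm(\chi(V^\circ)-\chi(V^\circ_c))$ for general $c$. By homogeneity this is $\mp\chi(V^\circ_1)$. Homogeneity also gives $\chi(\zeta)=-\chi(T_1)$, where $T_1=\{x\in T\mid U\neq0,\ g=1\}$.

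If $k=0$, then $V^\circ_1=T_1$. Let $k\geq1$ and project $V^\circ_1$ to $T$. Over a point with $U\neq0$, the fiber is the set of invertible $w'\in\Sym_k$ with $\tr(sw')=1-g$. Its Euler characteristic is $0$ if $g=1$, by homogeneity. If $g\neq1$, we may assume that $s$ is the identity. The fixed set of a maximal torus of $SO_k$ in the fiber is then a general affine hyperplane in $(\C^*)^{\lceil k/2\rceil}$, so the Euler characteristic is $(-1)^{\lceil k/2\rceil-1}$. Since $\chi(T\setminus\{U=0\})=0$, the part $U\neq0$ contributes $\pm\chi(T_1)$.

Suppose that $U(x)=0$ and $\Delta(x,\cdot)\neq0$. Take $0\neq a\in\ker M_0$. Then $b=M_1^Ta\neq0$, and row and column operations show that $\Delta$ is invariant under $w\mapsto w+bh^T+hb^T$ for all $h\in\C^k$. As $sb\neq0$, the fibers of $V_1^\circ$ and $V_0^\circ$ over $x$ are isomorphic. Hence the part $U=0$ contributes $\chi(V_0^\circ\cap\{U=0\})$, which is zero by homogeneity.\QED

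\section{The singular locus and the Landau equations}

We need a way to recognize characteristic covectors at degenerate points of a symmetric determinant. We use tangent cones, which were studied for graph hypersurfaces in \cite{Patterson}.

Let $d$ be a positive integer and let $L$ be a linear space of quadratic forms on a complex vector space. We say that $L$ is {\it $d$-full} if it contains a non-degenerate form and no non-zero homogeneous differential operator with constant coefficients on $L$ kills $(\det|_L)^{-d/2}$.

\begin{proposition}\label{prop:cone}
Let $C(\xi)$ be a holomorphic symmetric matrix and $h(\xi)$ a nowhere vanishing holomorphic function near $\xi_0$. Put $K=\ker C(\xi_0)$. For a tangent vector $\eta$, let $A(\eta)$ be the restriction to $K$ of the derivative of $C$ at $\xi_0$ in the direction $\eta$. Suppose that the image $L$ of $A$ is $d$-full. Then the principal symbol of every operator killing $h(\det C)^{-d/2}$ vanishes at $(\xi_0,\zeta)$ for all covectors $\zeta$ which vanish on $\ker A$.
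\end{proposition}

\pf
Put $r=\dim K$. By the Schur complement formula,
\[
\det C(\xi_0+\varepsilon\eta)=c\,\varepsilon^r\det A(\eta)+O(\varepsilon^{r+1}),\qquad c\neq0.
\]
Let $P$ be an operator of order $m$ killing the function, and let $\sigma$ be its principal symbol at $\xi_0$. In the coordinate $\eta$, the operator $\varepsilon^mP$ tends to $\sigma(\partial_\eta)$ as $\varepsilon\to0$. Locally on $\{\det A(\eta)\neq0\}$, the function multiplied by $\varepsilon^{rd/2}$ tends uniformly to a non-zero multiple of $(\det A(\eta))^{-d/2}$. Hence $\sigma(\partial_\eta)$ kills this limit. The image of $\sigma$ in $\Sym^mL$ then kills $(\det|_L)^{-d/2}$, so it is zero. This means that $\sigma$ vanishes on the annihilator of $\ker A$.\QED

For a simple graph $\Gamma$ on $\{1,\ldots,r\}$, let $L_\Gamma$ be the span of the monomials $f_i^2$ and $f_if_j$, $ij\in\Gamma$, in coordinates $f_1,\ldots,f_r$. The {\it Gram map} of $\Gamma$ sends $(a_1,\ldots,a_r)\in(\R^d)^r$ to the list of the products $a_i\cdot a_i$ and $a_i\cdot a_j$, $ij\in\Gamma$.

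\begin{proposition}\label{prop:full}
Suppose that $L_\Gamma$ is a limit, in the Grassmannian, of spaces obtained from $L$ by linear changes of coordinates. If the image of the Gram map of $\Gamma$ on $(\R^d)^r$ has an interior point, then $L$ is $d$-full.
\end{proposition}

\pf
For a real positive definite $A\in L_\Gamma$ we have
\[
(\det A)^{-d/2}=\pi^{-rd/2}\int_{(\R^d)^r}\exp\Big(-\sum_{i,j}A_{ij}\,a_i\cdot a_j\Big)da .
\]
Thus this function is the Laplace transform of a positive measure whose support has an interior point. If $\sigma(\partial)$ kills it, then $\sigma$ vanishes on the support, so $\sigma=0$. Hence $L_\Gamma$ is $d$-full.

The space $L$ contains a non-degenerate form, since $L_\Gamma$ does. For $\sigma\in\Sym^mL$, the expression $(\det A)^{m+d/2}\sigma(\partial)(\det A)^{-d/2}$ is a polynomial in $(\sigma,A)$. Its vanishing for all $A\in L$ is a closed condition on $(L,[\sigma])$ in a projective bundle over the Grassmannian. The condition is invariant under changes of coordinates. So if $L$ were not $d$-full, the same would be true of $L_\Gamma$.\QED

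A solution of the {\it Landau equations} at $(z,s)$ consists of $0\neq x\in\C^E$ and a complex $(\ell+k)\times n$ matrix $Q$, for some $n\geq1$, such that
\[
pp^T=s,\qquad x_e(q_e\cdot q_e+z_e)=0\quad(e\in E),\qquad
\sum_ex_ev_{ei}\,q_e=0\quad(1\leq i\leq\ell).
\]
Here $p$ consists of the last $k$ rows of $Q$, and $q_e=v_e^TQ$.

\begin{theorem}\label{th:landau}
Assume {\rm(\ref{eq:star})}. If $\det s\neq0$ and the Landau equations have a solution at $(z,s)$, then $(z,s)\in\Sing(I_G)$.
\end{theorem}

\pf
Let $S$ be a minimal sector containing the support $S_0$ of $x$. The loop parts of $v_e$, $e\in S\setminus S_0$, are independent modulo those of $S_0$. By changing the first $\ell$ rows of $Q$, we can therefore prescribe these $q_e$ without changing $q_e$ for $e\in S_0$. So we may assume $q_e\cdot q_e=-z_e$ for all $e\in S$.

The first $\ell$ rows of $M(x,0)Q$ vanish. Let $p'$ denote the remaining rows. The matrix $p^Tp'=Q^TM(x,0)Q$ is symmetric and $p$ has a right inverse. Hence $p'=wp$ with $w$ symmetric. For $\xi=(x,w)\in V_S$ we now have
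\[
M(\xi)Q=0,\qquad\langle\zeta,\eta\rangle=-\tr(Q^TM(\eta)Q)\quad(\eta\in V_S).
\]
Take $C=M|_{V_S}$ in Proposition \ref{prop:cone}. These identities show that $\zeta|_{V_S}$ vanishes on $\ker A$.

The space $L$ contains the squares of the restrictions to $K$ of the linear forms $v_e$, $e\in S$, and of the last $k$ coordinates. These linear forms span $K^*$. So $L$ contains $f_1^2,\ldots,f_r^2$ for some coordinates on $K$. Under a general one-parameter group of diagonal matrices, $L$ tends to a space spanned by monomials and containing all $f_i^2$, that is, to some $L_\Gamma$. By Proposition \ref{prop:full}, $L$ is $d'$-full for every positive integer $d'\geq r$. Proposition \ref{prop:cone} and (A) give
\[
(\xi,\zeta|_{V_S})\in\Ch(D\Delta_S^{-d'/2})\subset W(\Delta_S).
\]
As $\xi\neq0$, we have $\zeta|_{V_S}\in Z_S$, and Theorem \ref{th:main} applies.\QED

\section{The graph associated to an algebraic variety}

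Let $X$ be an irreducible variety over $\overline\Q$. We first encode $X$ by collinear triples of points, and then encode the triples by a graph with $k=0$.

The variety $X$ is birational to a geometric component $X_0$ of a hypersurface $\{P=0\}$, where $P\in\Z[t_1,\ldots,t_m]$ is irreducible over $\Q$. After translating a variable by an integer, we may assume that $P$ has coefficients of both signs.

\begin{proposition}\label{prop:staudt}
There are a finite set $\Pi$, a list ${\cal T}$ of triples in $\Pi$, and a smooth irreducible locally closed subvariety ${\cal R}\subset(\C^2)^\Pi$ with the following properties.
\begin{itemize}
\item[\rm(1)] ${\cal R}$ is birational to $PGL_3\times X$, and $\dim{\cal R}=2|\Pi|-|{\cal T}|$. Each projection ${\cal R}\to\C^2$ is dominant.
\item[\rm(2)] For $\pi=(\pi_j)\in{\cal R}$, each triple gives three distinct collinear points.
\item[\rm(3)] The differentials of the collinearity equations are linearly independent along ${\cal R}$.
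\end{itemize}
\end{proposition}

\pf
Write $P=P_+-P_-$, separating the terms by sign. Compute $P_+$ and $P_-$ from $1,t_1,\ldots,t_m$ by additions and multiplications, so that every intermediate value is a non-zero polynomial with non-negative coefficients and of degree at most $\deg P$. Such a polynomial is not divisible by $P$. Hence all the values are non-zero at a general point $t$ of $X_0$.

In $\PP^2$ put $O_0=(0:0:1)$, $O_1=(1:0:0)$, $O_2=(0:1:0)$ and, for $a\neq0$,
\[
A_1(a)=(a:0:1),\qquad A_2(a)=(0:a:1),\qquad A_3(a)=(1:-a:0).
\]
These three points lie on the three sides of the triangle $O_0O_1O_2$. Start with the $O_i$, and with $A_1(1)$, $A_2(1)$ and the $A_1(t_i)$ on their sides. The points $A_1(a)$, $A_2(ab)$, $A_3(b)$ are collinear, so each is the intersection of a side with the line through the other two. This constructs $A_3(1)$, converts any $A_i(a)$ into the other two, and constructs products. For a sum, construct $(a:b:1)$ as the intersection of $A_1(a)O_2$ and $A_2(b)O_1$. The line through this point and $A_3(1)$ meets $O_0O_1$ in $A_1(a+b)$.

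Let $\Pi$ have one element for each starting point and one for each step, even if a step reproduces an earlier point. Record one triple for each starting point on a side, and two triples for each step. Finally add the triple $(A_1(P_+),A_2(P_-),A_3(1))$, whose determinant is $P$. Since the values are non-zero, each triple consists of distinct points.

In each step the new point is cut out by two distinct lines. So the equations other than the last have independent differentials. Near our configuration they define a manifold with coordinates $(\gamma,t)\in PGL_3\times\C^m$, where $\gamma$ is determined by $O_0,O_1,O_2,A_1(1),A_2(1)$. On it the last equation is a unit times $P(t)$, and $dP\neq0$ at a general point of $X_0$. We take for ${\cal R}$ a sufficiently small dense open subset of $PGL_3\times X_0$.\QED

Put $n=|\Pi|$ and $\rho=|{\cal T}|$. The graph $G$ has the following vertices and edges:
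\begin{itemize}
\item three vertices $b_0,b_1,b_2$, joined in a triangle by three {\it base edges};
\item the elements of $\Pi$;
\item for each triple in ${\cal T}$, one vertex joined to its three members;
\item for each $j\in\Pi$, three vertices $j_1,j_2,j_3$, each joined to $j,b_0,b_1,b_2$.
\end{itemize}
We call the vertices of the last two kinds {\it test vertices}, and denote their sets by $W_3$ and $W_4$. The graph is simple and connected, all its vertices have degree at least three, and $|E|=3+3\rho+12n$.

Put $y_e=1/x_e$. For a function $f$ on the vertices with $f_{b_0}=0$, write $f_e$ for the difference of its values at the ends of $e$. Let $C(x)$ be the matrix of the quadratic form $\sum_ey_ef_e^2$. This Laplacian is the usual position space form of the Landau equations (see, e.g., \cite{KapL}). By the matrix-tree theorem,
\begin{equation}\label{eq:kirchhoff}
U(x)=\det C(x)\cdot\prod_ex_e .
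\end{equation}

We now define a subvariety $Y$ of the torus $T$. Put $\pi_{b_0}=(0,0)$, $\pi_{b_1}=(1,0)$, $\pi_{b_2}=(0,1)$. Shrink ${\cal R}$ so that the barycentric coordinates $(\beta_0,\beta_1,\beta_2)$ of each $\pi_j$, $j\in\Pi$, differ from $0$ and $1$. The neighbors $i$ of a test vertex $\omega$ satisfy an affine relation
\[
\sum_i\kappa_{\omega i}=0,\qquad\sum_i\kappa_{\omega i}\pi_i=0,
\]
which is unique up to scale. For $\omega\in W_4$ we take $\kappa_\omega=(\beta_0,\beta_1,\beta_2,-1)$. For $\omega\in W_3$ we normalize one coefficient to $1$. In both cases no non-empty proper subsum of the $\kappa_{\omega i}$ vanishes.

If $f_i=\pi_i\cdot(f_{b_1},f_{b_2})$, then $\sum_i\kappa_{\omega i}f_i^2$ is a quadratic form in $(f_{b_1},f_{b_2})$. Write it as $\sum_{e\ {\rm base}}c_{\omega e}f_e^2$. For $\omega\in W_4$ the coefficients are the products $\beta_i\beta_{i'}$, and all three are non-zero. For $\omega\in W_3$ at least one is non-zero, by the Vandermonde determinant. With one parameter $\mu_\omega\in\C^*$ for each test vertex, put
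\begin{equation}\label{eq:Y}
y_{\omega i}=\mu_\omega\kappa_{\omega i},\qquad
y_e=-\sum_\omega\mu_\omega c_{\omega e}\quad(e\mbox{ a base edge}).
\end{equation}
Shrink ${\cal R}$ so that each $c_{\omega e}$ is either identically zero or nowhere zero. Restrict $(\pi,\mu)$ to the dense open set where, for each base edge $e$, no non-empty sum of non-zero terms $\mu_\omega c_{\omega e}$ vanishes. Let $Y$ be the image of this set in $T$. We can recover $(\pi,\mu)$ from $x$ by regular functions, using the edges at $W_4$ for $\pi$. Hence $Y$ is a smooth irreducible locally closed cone, and
\begin{equation}\label{eq:codim}
\dim Y=(2n-\rho)+(\rho+3n)=5n,\qquad{\rm codim}\,Y=3+3\rho+7n.
\end{equation}
Let $\Sigma$ be the closure of the set of covectors $z$ which are conormal to $Y$ at some point. It is the cone over the projective dual of $Y$.

\begin{proposition}\label{prop:dual}
$\Sigma$ is an irreducible hypersurface, birational to the product of $X$ and an affine space.
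\end{proposition}

\pf
We show that a line through $x\in Y$ which lies in $\overline Y$ is the line $\C x$. Along such a line, $y_e(\tau)=y_e/(1+\tau a_e)$ for some constants $a_e$. The functions $1/(1+\tau a)$ with distinct $a$ are linearly independent.

For each test vertex we have $\sum_iy_{\omega i}(\tau)=0$. As no non-empty proper subsum of the $y_{\omega i}$ vanishes, the constants $a_{\omega i}$ have a common value $a_\omega$. Thus $\pi$ is constant along the line, and (\ref{eq:Y}) gives
\[
\frac{y_e}{1+\tau a_e}+\sum_\omega\frac{\mu_\omega c_{\omega e}}{1+\tau a_\omega}=0
\]
for each base edge. By the condition on $\mu$, we have $a_\omega=a_e$ whenever $c_{\omega e}\neq0$. The vertices in $W_4$ show that the three base edges have the same constant, and then all the constants are equal.

So the projectivization $\PP\overline Y$ contains no line through a general point. By the biduality theorem \cite[Chapter 1]{GKZ}, a general tangent hyperplane touches $\PP\overline Y$ along a linear space of dimension ${\rm codim}\,\Sigma-1$. This space must be a point. Hence $\Sigma$ is a hypersurface, and $\PP\Sigma$ is birational to the projectivized conormal bundle of $\PP Y$. Finally, $\PP Y$ is birational to $X\times PGL_3\times\PP^{\rho+3n-1}$.\QED

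\begin{proposition}\label{prop:four}
At any $x\in Y$, the space $L$ attached to $C$ in Proposition {\rm\ref{prop:cone}} is $d$-full for every integer $d\geq4$, and $\ker A$ is the tangent space of $Y$.
\end{proposition}

\pf
We first compute $K=\ker C(x)$. Let ${\cal A}$ be the space of those $f$ for which $f_j=\pi_j\cdot(f_{b_1},f_{b_2})$ for all $j\in\Pi$; the values at test vertices are arbitrary. The rows of $C$ at $W_4$ show that $K\subset{\cal A}$. For $f\in{\cal A}$ we have
\[
\sum_iy_{\omega i}(f_\omega-f_i)^2=\mu_\omega\sum_{e\ {\rm base}}c_{\omega e}f_e^2 .
\]
So by (\ref{eq:Y}) the form $C(x)$ vanishes identically on ${\cal A}$. The functions supported on $\Pi$ form a complement of ${\cal A}$. Therefore $K$ is defined in ${\cal A}$ by the rows at $\Pi$, namely
\begin{equation}\label{eq:kernel}
\sum_{\omega\ {\rm adjacent\ to}\ j}y_{\omega j}(f_j-f_\omega)=0\qquad(j\in\Pi).
\end{equation}
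Thus $f_{b_1},f_{b_2}$, the $f_\omega$ $(\omega\in W_3)$ and the $f_{j_1},f_{j_2}$ $(j\in\Pi)$ are coordinates on $K$. Let $B\subset K^*$ be the span of $f_{b_1}$ and $f_{b_2}$. We have
\[
f_{j_3}\equiv\alpha_jf_{j_1}+\alpha_j'f_{j_2}+g_j\pmod B,
\]
where $\alpha_j\alpha_j'\neq0$ and $g_j$ is a linear combination of the $f_\omega$, $\omega\in W_3$.

The space $L$ is spanned by the forms $f_e^2$ on $K$. We claim that it contains $B\cdot K^*$. The base edges give $B\cdot B$. Let $K_0\subset K$ be the zero set of $B$, and identify $B\cdot K^*/B\cdot B$ with $K_0^*\otimes\C^2$. The difference of the forms of two edges $\omega i$ and $\omega i'$ gives the element $f_\omega\otimes(\pi_i-\pi_{i'})$, up to a non-zero factor. By (\ref{eq:kernel}), a linear functional on $K_0^*\otimes\C^2$ is a family of covectors $\theta_\omega$ on $\C^2$, indexed by the test vertices, such that
\begin{equation}\label{eq:stress}
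\sum_{\omega\ {\rm adjacent\ to}\ j}\mu_\omega\kappa_{\omega j}\theta_\omega=0\qquad(j\in\Pi).
\end{equation}
Suppose that it kills all the elements above. Then $\theta_\omega=0$ for $\omega\in W_4$, and for $\omega\in W_3$ the covector $\theta_\omega$ is conormal to the line of the triple. In the latter case $\sum_j\kappa_{\omega j}\theta_\omega(d\pi_j)$ is a multiple of the differential of the collinearity equation, and the multiple is non-zero if $\theta_\omega\neq0$. So (\ref{eq:stress}) is a linear relation among these differentials. By Proposition \ref{prop:staudt} (3), all $\theta_\omega$ vanish. This proves the claim.

It follows that $L$ is spanned by $B\cdot K^*$ and the forms
\[
f_\omega^2\quad(\omega\in W_3),\qquad
f_{j_1}^2,\quad f_{j_2}^2,\quad(\alpha_jf_{j_1}+\alpha_j'f_{j_2}+g_j)^2\quad(j\in\Pi).
\]
These forms are independent modulo $B\cdot K^*$, because $f_{j_1}f_{j_2}$ occurs in only one of them. Hence
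\[
\dim L=3+2(\rho+2n)+\rho+3n=3+3\rho+7n.
\]
The rank of $C$ is constant on $Y$, so the tangent space of $Y$ is contained in $\ker A$. By (\ref{eq:codim}) they are equal.

Replace $f_\omega$ by $\varepsilon f_\omega$ for $\omega\in W_3$ and let $\varepsilon\to0$. Then $L$ tends to $L_\Gamma$, where $\Gamma$ joins each of $b_1,b_2$ to all other vertices, and its remaining edges are the pairs $j_1j_2$. Consider prescribed Gram entries on $\Gamma$ close to those of the identity matrix. Realize the vectors of $b_1,b_2$ in $\R^2\subset\R^4$. The products with these two vectors determine the projections of all other vectors to $\R^2$. What remains to be realized is a collection of positive definite blocks of size one or two, with no conditions between different blocks. Each block can be realized in the orthogonal plane. So the image of the Gram map has an interior point for $d\geq4$, and Proposition \ref{prop:full} applies.\QED

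\begin{theorem}\label{th:murphy}
For every irreducible variety $X$ over $\overline\Q$, there are a simple graph $G$ with $k=0$ and a hypersurface $\Sigma$, birational to the product of $X$ and an affine space, such that $\Sigma$ is an irreducible component of $\Sing(I_G)$ in each of the following cases:
\begin{itemize}
\item[\rm(1)] $d$ is an integer, $d\geq4$, and $\nu\in\C^E$ is arbitrary;
\item[\rm(2)] $d$ and $\nu$ satisfy {\rm(\ref{eq:star})}.
\end{itemize}
In both cases some branch of $I_G$ fails to be holomorphic along $\Sigma$. In case {\rm(1)}, the integral converges absolutely if all ${\rm Re}\,\nu_e>d/2$.
\end{theorem}

\pf
Let $z$ be conormal to $Y$ at $x$. In case (1), Propositions \ref{prop:cone} and \ref{prop:four} and (\ref{eq:kirchhoff}) give $(x,z)\in\Ch(D\varphi)$. So $z\in\Sing(I_G)$ by Proposition \ref{prop:fourier}. Taking $d=4$ and all $\nu_e=1$, we also get $(x,z)\in\Ch(DU^{-2})\subset W(U)$. Hence $\Sigma\subset Z_E$, and Theorem \ref{th:main} gives $\Sigma\subset\Sing(I_G)$ in case (2).

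The singular locus is a proper closed subset by Proposition \ref{prop:factors}, and $\Sigma$ is an irreducible hypersurface of the required birational type by Proposition \ref{prop:dual}. So it is a component. The assertion on branches is Proposition \ref{prop:true}. For convergence, note that on $\R_{>0}^E$ the polynomial $U$ is bounded below by any one of its monomials, and these are squarefree.\QED

\begin{corollary}
The components of the singular locus of a convergent Feynman integral in dimension four need not be unirational. Every number field is the field of definition of such a component.
\end{corollary}

\pf
For the first assertion, let $X$ be an elliptic curve. For the second, let $P$ be the minimal polynomial of a primitive element. The graph $G$ and all the formulas above depend only on $P$, and each root $\vartheta$ of $P$ gives a hypersurface $\Sigma_\vartheta$. The Galois group permutes these as it permutes the roots. They are distinct, because $\Sigma_\vartheta$ determines $\overline Y$ by biduality, and $\vartheta$ is a cross ratio of $O_0,O_1,A_1(1),A_1(t_1)$.\QED

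\begin{corollary}
Assume {\rm(\ref{eq:star})}. Every irreducible variety over $\overline\Q$ is stably birational to a component of $\Sing(I_{G'})$ for a trivalent graph $G'$ with $k=0$. The same holds for a graph $G'$ with one external momentum.
\end{corollary}

\pf
By splitting vertices, we obtain a trivalent graph $G'$ which gives $G$ when a forest is contracted. Then $E$ is a sector of $G'$ and $\Sigma\subset Z_E$. By Theorem \ref{th:main}, the product of $\Sigma$ and an affine space is a component for $G'$.

For the second assertion, remove a base edge $e$ from $G$ and regard its momentum as external. The polynomial $\Delta$ of the new graph is $-U$ with $x_e=-w$. So (\ref{eq:locus}) contains $\Sigma$ with $z_e=-s$. This is not the hyperplane $s=0$, since $\dim Y>1$. We apply Theorem \ref{th:main} again.\QED

\end{document}
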